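\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
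\DeclareMathOperator{\polylog}{polylog}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\outd}{\mathrm{out}}
\newcommand{\ind}{\mathrm{in}}

\begin{document}

\title{Quantum turnstile algorithms store only phases,\\ even on polynomial-length streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li, Nguyen and Woodruff (2014) showed that a classical algorithm for very long streams of insertions and deletions might as well be a linear sketch. We prove a quantum counterpart that holds already for streams of polynomial length. Every algorithm on $S$ qubits can be replaced by a public-coin algorithm on $2S+1$ qubits that only applies commuting phase gates and measures once, at the end. We also show that algorithms of this form keep the exponential quantum advantage for maximum directed cut.
\end{abstract}

\section{Introduction}

Aaronson and Drucker~\cite{AD11} observed that a two-state quantum automaton can tell a fair coin from a coin of known, arbitrarily small bias. It rotates its state one way on heads and the other way on tails, so that the difference of the two counts is held in a phase. Kindler and O'Donnell~\cite{KO17} then showed that no quantum automaton works for all biases at once, by studying which part of a quantum memory survives a long random input. A broader question lies behind both works. What can a small quantum memory retain about a long stream of increments and decrements, and is rotation the only trick?

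The natural setting for this question is the \emph{turnstile model}. A vector in $\Z^n$ starts at zero and receives updates one coordinate at a time, and the algorithm must answer a question about its final value~$x$. Earlier results are best sorted by three distinctions:
\begin{enumerate}
    \item The memory may be classical or quantum.
    \item The stream may contain only insertions, or deletions as well.
    \item The algorithm may have to handle very long streams, or only streams of polynomial length.
\end{enumerate}
For classical memory with deletions, the answer is known. Building on Ganguly~\cite{Gan08}, Li, Nguyen and Woodruff~\cite{LNW14} showed that an algorithm that handles very long streams can be replaced, with logarithmic overhead, by one that stores a linear function of~$x$. This was extended to streams that never go negative in~\cite{AHLW16}. Versions for polynomial length are due to Hosseini, Lovett and Yaroslavtsev~\cite{HLY19} for modular updates, and to Jiang, Liu and Yu~\cite{JLY26} for integer updates. Kallaugher and Price~\cite{KP20} showed that the equivalence fails if the stream is very short or its intermediate entries are tightly bounded.

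Quantum memory can be exponentially more powerful~\cite{LG06,GKKRW07}. Notably, Kallaugher, Parekh and Voronova~\cite{KPV24} found an exponential advantage for approximating maximum directed cut in insertion-only streams, using an algorithm that measures its memory as the edges arrive. We know of no structure theorem for quantum algorithms, for streams of any length.

In this work we prove one. A \emph{phase sketch} of $x$ is a state of the form
\[
    \sum_j \alpha_j\, e^{2\pi i\la \theta_j, x\ra}\ket{j},
\]
where the amplitudes $\alpha_j$ and the frequencies $\theta_j\in\R^n$ do not depend on~$x$. The rotating qubit above is the smallest nontrivial example. Here is an informal version of our main result; the precise one is Theorem~\ref{thm:formal}.

\begin{theorem}\label{thm:main}
Suppose a problem about vectors $x\in\Z^n$ with polynomially bounded entries is solved by a one-pass quantum algorithm with $S$ qubits, on all turnstile streams of a sufficiently large polynomial length. Then it is solved, with nearly the same error probability, by measuring a public-coin phase sketch on $2S+1$ qubits.
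\end{theorem}

A phase sketch can itself be maintained on a stream of any length. So, up to a factor of two, the quantum space complexity of a turnstile problem is the size of its smallest phase sketch. Intermediate measurements, noncommuting gates and access to a clock save nothing beyond that factor. As in the classical theorems, only memory is counted: the sketch need not be efficient to prepare or to measure.

One might suspect that so rigid a model has no useful quantum advantage left. Our second result shows that it does.

\begin{theorem}\label{thm:dicut}
There is a phase sketch on $\polylog(N)$ qubits that, with probability at least $2/3$, gives a $0.48$-approximation to the value of the maximum directed cut of an $N$-vertex multigraph with $\poly(N)$ arcs.
\end{theorem}

Classically, any constant ratio above $4/9$ requires $\Omega(\sqrt N)$ bits, even without deletions~\cite{CGV20}. Thus the exponential advantage of~\cite{KPV24} survives arbitrary deletions.

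The proof of Theorem~\ref{thm:main} rests on a quantitative description of the channels that lose almost no information.

\section{Classical and quantum sketches}

We now define the models and state the main theorem precisely. Throughout, $\ee(t)=e^{2\pi i t}$, all Hilbert spaces are finite-dimensional, and a \emph{state} is a density operator. We write $\calB(\calK)$ for the space of operators on~$\calK$, with the Hilbert--Schmidt inner product $\la X,Y\ra=\tr(X^\dagger Y)$ and the corresponding norm.

\paragraph{Streams and algorithms.}
An \emph{update} is one of the vectors $0,\pm e_1,\dots,\pm e_n\in\Z^n$. A \emph{stream} is a sequence $u_1,\dots,u_L$ of updates. It is \emph{strict} if all its partial sums are entrywise nonnegative, as they are when edges are inserted into and deleted from a multigraph.

An \emph{$S$-qubit algorithm} for streams of length~$L$ has memory $\C^d$, where $d=2^S$. It is specified by an initial state, a channel $\Phi_{t,u}$ for each time~$t$ and update~$u$, and a final measurement with finitely many outcomes. At time $t$ it applies $\Phi_{t,u_t}$. It may also use \emph{public coins}, meaning that all of this data is drawn at random, independently of the stream, at no cost in memory. A quantum automaton in the sense of~\cite{KO17} is an algorithm whose channels do not depend on~$t$. The update $0$ serves only as padding, and such an automaton may simply ignore it.

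\paragraph{Sketches.}
A classical linear sketch stores $h(x)$ for a homomorphism $h$ from $\Z^n$ to a finite abelian group~$H$. The quantum notion is the following.

\begin{definition}
A \emph{phase sketch on $S$ qubits} consists of frequencies $\theta_1,\dots,\theta_D\in\R^n$ with $D\le 2^S$, a unit vector $\alpha\in\C^D$, and a measurement on~$\C^D$. Its output on~$x$ is the result of measuring
\[
    \ket{\psi(x)}=\sum_{j=1}^D\alpha_j\,\ee(\la\theta_j,x\ra)\ket{j}.
\]
A \emph{public-coin} phase sketch is a probability distribution over phase sketches.
\end{definition}

To maintain $\ket{\psi(x)}$, one responds to the update $u$ by multiplying each $\ket j$ by $\ee(\la\theta_j,u\ra)$. A linear sketch is a special case: the Fourier transform of $\ket{h(x)}$ over~$H$ has the form above. A tensor product of phase sketches is again a phase sketch, and so is a normalized direct sum.

Our main theorem is a simulation statement. It makes no assumption about what the algorithm computes.

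\begin{theorem}\label{thm:formal}
Let $n,S,B\ge1$ be integers and let $0<\eps\le\frac12$. There are integers $L=\poly(n,S,B,1/\eps)$ and $Q=O(B/\eps)$, and for each $x\in\Z^n$ with $\|x\|_1\le B$ a distribution $\calD_x$ on streams of length~$L$ with sum~$x$, such that the following hold.
\begin{enumerate}
    \item If $x\ge0$, then $\calD_x$ is supported on strict streams.
    \item For every $S$-qubit algorithm $\calA$ for streams of length $L$, there is a public-coin phase sketch on $2S+1$ qubits, with frequencies in $\frac1Q\Z^n$, whose output on each such~$x$ is within total variation distance~$\eps$ of the output of $\calA$ on a stream drawn from~$\calD_x$.
\end{enumerate}
\end{theorem}

The next corollary is the formal version of Theorem~\ref{thm:main}. A \emph{problem} assigns a set of correct outputs to each $x$ in a set $\calX\subseteq\{x:\|x\|_1\le B\}$.

\begin{corollary}\label{cor:main}
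Suppose an $S$-qubit algorithm solves a problem with error probability at most~$\delta$ on every stream of length $L$ with sum in~$\calX$. (If all vectors in $\calX$ are nonnegative, strict streams suffice.) Then the problem is solved by each of the following:
\begin{enumerate}
    \item a public-coin phase sketch on $2S+1$ qubits, with error $\delta+\eps$;
    \item a phase sketch without coins on $2S+O(\log(n\log(2B)/\eps))$ qubits, with error $\delta+2\eps$;
    \item a protocol with error $\delta+\eps$ in which any number of players, whose vectors sum to $x$, simultaneously send $2S+1$ classical bits each to a referee, using shared coins and entanglement.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item is immediate from Theorem~\ref{thm:formal}.

The second is Newman's argument~\cite{New91}. Sample $O(\log(2|\calX|)/\eps^2)$ sketches. By Hoeffding's inequality and a union bound, for some sample the average error is at most $\delta+2\eps$ on every $x\in\calX$. Take the normalized direct sum of these sketches, and use $|\calX|\le(2B+1)^n$.

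For the third, the players and the referee share $\sum_j\alpha_j\ket j\ket j\cdots\ket j$. Each player applies the phases for its own vector, measures its register in the Fourier basis of~$\Z_D$, and sends the outcome. The referee is left with $\ket{\psi(x)}$, up to phases determined by the messages, which it undoes.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

In this section we reduce Theorem~\ref{thm:formal} to a single statement about channels, Theorem~\ref{thm:subspace}. The reduction is given in full. We will obtain distance $5\eps$, which suffices after rescaling~$\eps$.

The plan is to feed the algorithm a long random walk. Its information about the position of the walk cannot increase, so on a typical step almost none is lost. We show that on such a step the memory can be reconstructed from a state that involves only $2d^2$ frequencies.

The distributions $\calD_x$ will not depend on~$\calA$. We may therefore fix the public coins of~$\calA$, and average over them at the end. Set $d=2^S$ and
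\begin{gather*}
    k=\Bigl\lceil \frac{S\ln(d/\eps^4)}{\eps^2}\Bigr\rceil,\qquad
    w=\Bigl\lceil \frac{k^2n^2}{\eps^2}\Bigr\rceil,\qquad
    W=\Bigl\lceil\frac{nw}{\eps^2}\Bigr\rceil,\qquad
    Q=\Bigl\lceil\frac{2\pi B}{\eps}\Bigr\rceil,\\
    M=QW,\qquad L=(k+2)nM.
\end{gather*}
We work in the group $G=\Z_M^n$, with characters $\chi_\gamma(z)=\ee(\la\gamma,z\ra/M)$ for $\gamma\in G$.

\paragraph{A random stream with sum $x$.}
The steps of the walk are drawn from the product distribution $\mu=\mu_1^{\otimes n}$ on~$G$, where $\mu_1$ is the Fej\'er kernel
\[
    \mu_1(y)=\frac1{Mw}\Bigl|\sum_{a=0}^{w-1}\ee(ay/M)\Bigr|^2,\qquad y\in\Z_M.
\]
Expanding the square shows that $\mu_1$ is a probability distribution, and that
\begin{equation}\label{eqn:bandlimited}
    \sum_y\mu(y)\chi_\gamma(y)=0\quad\text{if some coordinate of $\gamma$ is at distance at least $w$ from $0$ in $\Z_M$.}
\end{equation}
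We represent steps by integers in $(-M/2,M/2]$. For $y\neq0$ the geometric sum above has modulus at most $M/(2|y|)$. Hence $y^2\mu_1(y)\le M/(4w)$, and summing over $y$ gives
\begin{equation}\label{eqn:short}
    \E_{y\sim\mu_1}|y|\le\Bigl(\E_{y\sim\mu_1}y^2\Bigr)^{1/2}\le\frac{M}{2\sqrt w}.
\end{equation}

Choose $\ell\in\{1,\dots,k\}$ and $Z_0\in G$ uniformly, and choose $Y_1,\dots,Y_k\sim\mu$, all independently. Working in~$G$, put
\[
    Z_j=Z_0+Y_1+\dots+Y_j,\qquad r=Z_\ell-x.
\]
We represent the $Z_j$ and $r$ by vectors in the box $\{0,\dots,M-1\}^n$. The stream consists of \emph{blocks} with sums
\begin{equation}\label{eqn:stream}
    Z_0,\ Y_1,\ \dots,\ Y_\ell,\ -r,
\end{equation}
followed by zeros up to length~$L$. Each block is written in a fixed way, changing every coordinate monotonically, and is padded with zeros to length exactly~$nM$.

Say that the stream \emph{wraps} if one of the integer vectors $Z_{j-1}+Y_j$ (for $j\le\ell$) or $Z_\ell-x$ lies outside the box. Since $Z_{j-1}$ is uniform and independent of~$Y_j$, and $Z_\ell$ is uniform, \eqref{eqn:short} bounds the probability of this by
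\[
    \frac{kn}{2\sqrt w}+\frac BM\le\eps.
\]
A stream that does not wrap has sum exactly~$x$, and it is strict if $x\ge0$. Let $\calD_x$ be the distribution of the stream conditioned on not wrapping. It now suffices to simulate $\calA$ on the unconditioned stream~\eqref{eqn:stream} to within~$4\eps$.

\paragraph{A step that loses little information.}
Let $\rho_j(z)$ be the average state of the memory after reading the blocks $Z_0,Y_1,\dots,Y_j$, conditioned on $Z_j=z$. These states do not depend on~$x$. For $1\le j\le k$, define a state on $\calK=\C^G\otimes\C^d$ by
\[
    \omega_j(z)=\sum_y\mu(y)\ket y\bra y\otimes\rho_{j-1}(z-y).
\]
Given $Z_j=z$, the step $Y_j$ still has distribution~$\mu$. So $\omega_j(z)$ is the joint state of $Y_j$ and the memory just before that step is read. Therefore
\[
    \rho_j(z)=\Psi_j(\omega_j(z)),
\]
where $\Psi_j$ is the channel that measures $y$, runs $\calA$ on the corresponding block, and discards~$y$.

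Let $D(\omega\|\tau)=\tr\omega(\ln\omega-\ln\tau)$ denote relative entropy. For a finite family of states $\omega=(\omega(z))_z$ with average~$\tau$, its \emph{Holevo information} is
\[
    I(\omega)=\E_z D(\omega(z)\|\tau),
\]
where $z$ is uniform. This quantity cannot increase under a channel, and for states on $\C^d$ it lies in $[0,\ln d]$.

Let $\sigma=\E_z\rho_{j-1}(z)$. The average of the family $\omega_j$ is $\tau=\mu\otimes\sigma$, and comparing diagonal blocks gives $I(\omega_j)=I(\rho_{j-1})$. Thus the losses $g_j=I(\omega_j)-I(\rho_j)$ are nonnegative and their sum telescopes:
\begin{equation}\label{eqn:loss}
    \E_\ell g_\ell\le\frac{\ln d}{k}\le\frac{\eps^2}{\ln(d/\eps^4)}.
\end{equation}
We also have $\rho^2\preceq\rho$ for every state $\rho$. Taking inverses on supports, this gives
\begin{equation}\label{eqn:kappa}
    \E_z\tr\bigl(\omega_j(z)^2\tau^{-1}\bigr)=\E_z\tr\bigl(\rho_{j-1}(z)^2\sigma^{-1}\bigr)\le\tr(\sigma\sigma^{-1})\le d.
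\end{equation}

The technical heart of the paper says that when so little is lost, the \emph{square roots} of the states lie near a small subspace.

\begin{theorem}\label{thm:subspace}
Let $\omega=(\omega(z))_z$ be a finite family of states on $\calK$, with average $\tau$. Let $\Psi$ be a channel from $\calK$ to $\C^d$, and put $g=I(\omega)-I(\Psi\omega)$. Suppose that $\kappa\ge1$ and $\E_z\tr(\omega(z)^2\tau^{-1})\le\kappa$. Then there is a subspace $\calV\subseteq\calB(\calK)$ of dimension at most $d^2$ such that, for every $0<\eps<1$,
\[
    \E_z\dist\bigl(\sqrt{\omega(z)},\calV\bigr)^2\le2\eps^2+2g\ln(\kappa/\eps^4).
\]
\end{theorem}

We prove this in Section~\ref{sec:last}. For now, apply it to $\omega_\ell$ and $\Psi_\ell$, taking $\kappa=d$ by~\eqref{eqn:kappa}. Let $\Pi$ be the orthogonal projection onto~$\calV$, and let $\eta_\ell^2$ be the mean squared distance in the theorem. By~\eqref{eqn:loss},
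\begin{equation}\label{eqn:eta}
    \E_\ell\eta_\ell^2\le4\eps^2.
\end{equation}

\paragraph{Few frequencies.}
Fix $\ell$, and take the Fourier expansion $\sqrt{\rho_{\ell-1}(z)}=\sum_\gamma\chi_\gamma(z)v_\gamma$. Since $\omega_\ell(z)$ is block diagonal,
\[
    \sqrt{\omega_\ell(z)}=\sum_\gamma\chi_\gamma(z)\,b_\gamma,\qquad\text{where }
    b_\gamma=\Bigl(\sum_y\sqrt{\mu(y)}\,\overline{\chi_\gamma(y)}\ket y\bra y\Bigr)\otimes v_\gamma.
\]
The square root of a state is a unit vector in $\calB(\calK)$, so Parseval's identity gives
\begin{equation}\label{eqn:parseval}
    \sum_\gamma\|b_\gamma\|^2=1,\qquad\sum_\gamma\|b_\gamma-\Pi b_\gamma\|^2=\eta_\ell^2.
\end{equation}
Moreover, by~\eqref{eqn:bandlimited}, the vectors $b_\gamma$ and $b_{\gamma'}$ are orthogonal whenever $\gamma$ and $\gamma'$ are at distance at least $w$ in some coordinate.

We group the frequencies into separated cubes. Given a shift $s\in G$, define
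\[
    C_a=\bigl\{s+Wa+c \;:\; c\in\{0,\dots,W-w\}^n\bigr\},\qquad a\in\{0,\dots,Q-1\}^n.
\]
For uniform $s$, any fixed $\gamma$ lies outside all the cubes with probability at most $n(w-1)/W\le\eps^2$. We can thus fix $s$ so that the frequencies outside the cubes have total weight $\sum\|b_\gamma\|^2\le\eps^2$.

Let $P_a$ be the orthogonal projection onto the span of $\{b_\gamma:\gamma\in C_a\}$. Points of different cubes are at distance at least $w$ in some coordinate, so these projections are mutually orthogonal. Hence $\sum_a\tr(\Pi P_a)\le\tr\Pi\le d^2$, and the set
\[
    J=\{a:\tr(\Pi P_a)\ge\tfrac12\}
\]
has at most $2d^2$ elements.

If $a\notin J$ and $\gamma\in C_a$, then $\|\Pi b_\gamma\|^2\le\tr(\Pi P_a)\|b_\gamma\|^2\le\frac12\|b_\gamma\|^2$. In that case $\|b_\gamma\|^2\le2\|b_\gamma-\Pi b_\gamma\|^2$. Using~\eqref{eqn:parseval}, we conclude that
\begin{equation}\label{eqn:outside}
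    \sum_{\gamma\notin\bigcup_{a\in J}C_a}\|b_\gamma\|^2\le\eps^2+2\eta_\ell^2.
\end{equation}

\paragraph{The sketch.}
For $r\in G$ and $a\in J$, define
\[
    B_a(r)=\sum_{\gamma\in C_a}\chi_\gamma(r)\,b_\gamma,\qquad
    \phi(r,x)=\chi_s(x)\sum_{a\in J}\ee(\la a,x\ra/Q)\,B_a(r).
\]
If $\gamma\in C_a$ and $\|x\|_1\le B$, then $\chi_\gamma(x)$ differs from $\chi_s(x)\,\ee(\la a,x\ra/Q)$ by at most $2\pi WB/M\le\eps$. Parseval's identity in the variable~$r$, together with~\eqref{eqn:outside}, therefore gives
\begin{equation}\label{eqn:close}
    \E_r\bigl\|\sqrt{\omega_\ell(r+x)}-\phi(r,x)\bigr\|^2\le2\eps^2+2\eta_\ell^2.
\end{equation}

The public coins of the sketch are $\ell$ and $r$, both uniform. Its state is the normalization of
\[
    \sum_{a\in J}\|B_a(r)\|\;\ee(\la a,x\ra/Q)\ket a,
\]
which occupies at most $2S+1$ qubits. (If all the $B_a(r)$ vanish, use an arbitrary constant output.) To describe its measurement, regard a unit vector $X\in\calB(\calK)$ as a pure state on two copies of~$\calK$, whose first marginal is $XX^\dagger$. The measurement has three steps:
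\begin{enumerate}
    \item Apply the map $\ket a\mapsto B_a(r)/\|B_a(r)\|$, omitting zero terms. This is an isometry, because the $B_a(r)$ are orthogonal. It produces $\phi(r,x)/\|\phi(r,x)\|$, up to a global phase.
    \item Discard the second copy of $\calK$, and apply $\Psi_\ell$.
    \item Run $\calA$ on the rest of the stream, namely the block $-r$ and the padding, and report its output.
\end{enumerate}
None of these steps depends on~$x$.

Suppose the first step had produced $\sqrt{\omega_\ell(r+x)}$ exactly. The second step would then produce $\rho_\ell(r+x)$. In the stream~\eqref{eqn:stream}, the pair $(\ell,r)$ is uniform, and conditioned on it the memory before the last block is precisely $\rho_\ell(r+x)$. So the output would be distributed exactly like that of~$\calA$.

The trace distance between the pure states defined by a unit vector $u$ and a nonzero vector $\phi$ is the sine of their angle, which is at most $\|u-\phi\|$. (When $\phi=0$, the bound $\|u-\phi\|=1$ is trivially valid for the outputs.) By~\eqref{eqn:close}, \eqref{eqn:eta} and Cauchy--Schwarz, the output of the sketch is therefore within $\sqrt{10}\,\eps\le4\eps$ of the output of~$\calA$. This proves Theorem~\ref{thm:formal}, given Theorem~\ref{thm:subspace}.

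\begin{remark}
If the problem depends only on $x$ modulo~$q$, the same proof works with $M=Q=q$ and $W=w=1$. The steps are then uniform, each cube is a single frequency, and wrapping is harmless. No bound on $x$ is needed. The frequencies lie in $\frac1q\Z^n$, and the stream has length $O(nqS(S+\log(1/\eps))/\eps^2)$.
\end{remark}

\subsection{Intuition for Theorem~\ref{thm:subspace}}

Consider first the classical case with no loss. The $\omega(z)$ are then probability distributions, and $g=0$ says that the $d$-valued output of $\Psi$ is a sufficient statistic for~$z$. So each likelihood ratio $\omega(z)/\tau$ is a function of this statistic, and its square root is one too. The vectors $\sqrt{\omega(z)}$ thus all have the form $f\cdot\sqrt\tau$, with $f$ in a fixed space of dimension~$d$.

In the quantum case, functions of the output become $d\times d$ matrices, pulled back through the channel. This is the source of the dimension $d^2$, and of the factor two in Theorem~\ref{thm:main}. The lossless case is part of Petz's theory of sufficiency~\cite{Pet86}. It is closely related to the structure theory of fixed points that~\cite{KO17} use to analyze infinitely long inputs.

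After polynomially many steps, however, the loss is only polynomially small, while $d$ may be exponentially large. We need a robust statement whose error depends only \emph{logarithmically} on~$d$. To get it, we write both the relative entropy and the square root as integrals of the same resolvents. The loss controls the error at all scales together, and only logarithmically many scales matter. This resolvent method is due to Petz~\cite{Pet03}. It was developed into stability estimates for the data processing inequality by Carlen and Vershynina~\cite{CV20} and by Gao and Wilde~\cite{GW21}. The next section adapts it to give the estimate we need.

\section{The last step: proof of Theorem~\ref{thm:subspace}}\label{sec:last}

Let $\Psi^\dagger$ be the adjoint of $\Psi$. It is unital and completely positive, and we use one standard consequence of this.

\begin{fact}[Kadison--Schwarz inequality]\label{fact:ks}
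For every $A\in\calB(\C^d)$ we have $\Psi^\dagger(A)^\dagger\,\Psi^\dagger(A)\preceq\Psi^\dagger(A^\dagger A)$.
\end{fact}

Every $\omega(z)$ is supported in the support of~$\tau$. We may therefore restrict $\calK$ to that support and assume that $\tau$ is invertible. Put $\xi=\sqrt\tau$, a unit vector in $\calB(\calK)$, and define
\[
    \calV=\{\Psi^\dagger(A)\,\xi:A\in\calB(\C^d)\}.
\]
This subspace has dimension at most $d^2$, contains $\xi$, and does not depend on~$z$.

Fix $z$ for the moment, and write $\omega=\omega(z)$. Define the linear map $\Delta(X)=\omega X\tau^{-1}$ on $\calB(\calK)$. It is the product of two commuting positive semidefinite maps, namely left multiplication by $\omega$ and right multiplication by~$\tau^{-1}$. It follows that
\begin{equation}\label{eqn:modular}
    \Delta^{1/2}\xi=\sqrt\omega,\qquad
    \|\Delta\xi\|^2=\tr(\omega^2\tau^{-1}),\qquad
    \la\xi,(\Delta\ln\Delta)\xi\ra=D(\omega\|\tau).
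\end{equation}
For $t>0$, let
\[
    X_t=(\Delta+t)^{-1}\xi,\qquad R(t)=\la\xi,X_t\ra.
\]
Define $X'_t$ and $R'(t)$ in the same way from $\omega'=\Psi(\omega)$ and $\tau'=\Psi(\tau)$, working on the support of~$\tau'$.

\begin{lemma}\label{lem:resolvent}
For every $t>0$, we have $t\cdot\dist(X_t,\calV)^2\le R(t)-R'(t)$.
\end{lemma}

\begin{proof}
For $A\in\calB(\calK)$, define
\[
    F(A)=2\operatorname{Re}\tr(\tau A)-\tr(\omega AA^\dagger)-t\tr(\tau A^\dagger A).
\]
With $X=A\xi$, this equals $2\operatorname{Re}\la\xi,X\ra-\la X,(\Delta+t)X\ra$. Completing the square,
\begin{equation}\label{eqn:square}
    F(A)=R(t)-\bigl\la A\xi-X_t,\,(\Delta+t)(A\xi-X_t)\bigr\ra\le R(t)-t\|A\xi-X_t\|^2.
\end{equation}
Define $F'$ likewise from $\omega'$ and $\tau'$. Let $A'=X'_t\,(\tau')^{-1/2}$, extended by zero outside the support of~$\tau'$. The same computation gives $F'(A')=R'(t)$.

Now take $A=\Psi^\dagger(A')$. Then $\tr(\tau A)=\tr(\tau'A')$. Fact~\ref{fact:ks}, applied to $A'$ and to its adjoint, gives
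\[
    \tr(\tau A^\dagger A)\le\tr(\tau'A'^\dagger A'),\qquad
    \tr(\omega AA^\dagger)\le\tr(\omega'A'A'^\dagger).
\]
Hence $F(A)\ge F'(A')=R'(t)$. Since $A\xi\in\calV$, the lemma follows from~\eqref{eqn:square}.
\end{proof}

It remains to integrate over~$t$. We use two elementary identities, valid for all $s\ge0$:
\begin{equation}\label{eqn:integrals}
    s\ln s=\int_0^\infty\Bigl(\frac s{1+t}-1+\frac t{s+t}\Bigr)dt,\qquad
    \sqrt s=\frac1\pi\int_0^\infty\frac s{s+t}\,\frac{dt}{\sqrt t}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
We have $\la\xi,\xi\ra=\la\xi,\Delta\xi\ra=1$. So the first identity in~\eqref{eqn:integrals}, together with~\eqref{eqn:modular}, gives
\[
    D(\omega\|\tau)=\int_0^\infty\Bigl(\frac1{1+t}-1+tR(t)\Bigr)dt.
\]
The same formula holds for $\omega'$, $\tau'$ and $R'$. Subtracting, and applying Lemma~\ref{lem:resolvent},
\begin{equation}\label{eqn:gz}
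    g_z:=D(\omega\|\tau)-D(\omega'\|\tau')=\int_0^\infty t\bigl(R(t)-R'(t)\bigr)\,dt\ge\int_0^\infty\dist(tX_t,\calV)^2\,dt.
\end{equation}

Let $U_t=\Delta(\Delta+t)^{-1}\xi=\xi-tX_t$. The second identity in~\eqref{eqn:integrals} gives
\[
    \sqrt\omega=\frac1\pi\int_0^\infty U_t\,\frac{dt}{\sqrt t}.
\]
We have three bounds on $\dist(U_t,\calV)$. It is at most $\|U_t\|\le1$. It equals $\dist(tX_t,\calV)$, because $\xi\in\calV$. And it is at most $\|U_t\|\le\|\Delta\xi\|/t$.

Set $a=\eps^2$ and $b=\kappa/\eps^2$, and use the three bounds on the ranges $(0,a)$, $(a,b)$ and $(b,\infty)$ respectively. Distance to $\calV$ is a seminorm, so
\begin{align*}
    \pi\cdot\dist(\sqrt\omega,\calV)
    &\le2\sqrt a+\int_a^b\dist(tX_t,\calV)\,\frac{dt}{\sqrt t}+\frac{2\|\Delta\xi\|}{\sqrt b}\\
    &\le2\sqrt a+\sqrt{g_z\ln(b/a)}+\frac{2\|\Delta\xi\|}{\sqrt b},
\end{align*}
where the second line uses Cauchy--Schwarz and~\eqref{eqn:gz}.

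Finally, let $z$ vary. The average of $g_z$ is $g$, and by~\eqref{eqn:modular} the average of $\|\Delta\xi\|^2$ is at most~$\kappa$. The triangle inequality in $L_2$ gives
\[
    \Bigl(\E_z\dist\bigl(\sqrt{\omega(z)},\calV\bigr)^2\Bigr)^{1/2}\le\frac1\pi\Bigl(4\eps+\sqrt{g\ln(\kappa/\eps^4)}\Bigr).
\]
By Cauchy--Schwarz, the square of the right side is at most $\frac{17}{\pi^2}\bigl(\eps^2+g\ln(\kappa/\eps^4)\bigr)$, and $17/\pi^2<2$.
\end{proof}

\section{Directed cuts: proof of Theorem~\ref{thm:dicut}}

The input $x$ now lists the multiplicities $x_e\ge0$ of the arcs $e=(u,v)$, $u\ne v$, on $N$ vertices. The total $m=\sum_ex_e$ is at most a known polynomial in~$N$, and we may assume $m>0$. Let $\OPT$ be the largest total multiplicity of arcs leaving a set of vertices. A uniformly random set shows that $\OPT\ge m/4$. Write $\deg(u)=\outd(u)+\ind(u)$, and define the \emph{bias} $b_u=\outd(u)/\deg(u)$. We need the following result.

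\begin{fact}[Feige and Jozeph~\cite{FJ15}]\label{fact:fj}
There is a step function $f:[0,1]\to[0,1]$ such that, in every weighted directed graph, selecting each vertex $u$ independently with probability $f(b_u)$ gives a directed cut of expected weight at least $0.483\cdot\OPT$.
\end{fact}

The strategy of estimating the value of this random cut, after smoothing, comes from Saxena, Singer, Sudan and Velusamy~\cite{SSSV23}, and it is also followed in~\cite{KPV24}. Our task is to carry it out with phases alone. We combine hashing in the style of~\cite{CM05} with the Hadamard decoding of~\cite{BV97}.

\paragraph{Smoothing.}
Let $\delta=10^{-4}$, and let $\zeta$ be a random variable in $[0,1]$ with a smooth density on~$\R$. Extend $f$ by zero, and put $h(b)=\E f((1-\delta)b+\delta\zeta)$. This is a smooth function on $\R$ with values in $[0,1]$. Define
\[
    V=\sum_{e=(u,v)}x_e\,h(b_u)\bigl(1-h(b_v)\bigr).
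\]
This is the expected weight of a random cut, so $V\le\OPT$.

For a lower bound, draw independent copies $\zeta_u$ of $\zeta$. Attach to each vertex $u$ an outgoing arc and an incoming arc, with new endpoints, of weights $\zeta_u$ and $1-\zeta_u$ times $\frac{\delta}{1-\delta}\deg(u)$. The bias of $u$ becomes $(1-\delta)b_u+\delta\zeta_u$. Apply Fact~\ref{fact:fj} to the enlarged graph, discard the new arcs, and average over the~$\zeta_u$. This gives
\[
    V\ge0.483\cdot\OPT-\tfrac{2\delta}{1-\delta}\,m\ge0.482\cdot\OPT.
\]
It therefore suffices to estimate $V$ to within $\delta m$, and to output the estimate minus~$\delta m$.

\paragraph{Scales.}
Write $V=\la p,q\ra$, where $p_e=\sqrt{x_e}\,h(b_u)$ and $q_e=\sqrt{x_e}\,(1-h(b_v))$. Both vectors have norm at most $\sqrt m$. We describe how to approximate $p$. The vector $q$ is treated in the same way, with heads in place of tails and $1-h$ in place of~$h$.

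Fix a smooth function $\lambda$ supported on $[\frac12,2]$ such that $\sum_{j\ge0}\lambda(t/2^j)=1$ for all $t\ge1$. Fix also a smooth, compactly supported function $F$ on $\R^3$ which, for $t_1,t_2\ge0$, satisfies
\[
    F(t,t_1,t_2)=\operatorname{sign}(t)\sqrt{|t|}\,\lambda(|t|)\cdot\lambda(t_1+t_2)\,h\Bigl(\frac{t_1}{t_1+t_2}\Bigr).
\]
Then $p=\sum_{\alpha,\beta}p^{\alpha,\beta}$, where $\alpha,\beta\ge1$ range over powers of two and
\[
    p^{\alpha,\beta}_e=\sqrt\alpha\,F\bigl(x_e/\alpha,\ \outd(u)/\beta,\ \ind(u)/\beta\bigr)\qquad\text{for }e=(u,v).
\]
Assume for now that we know a number $\bar m\in[m,2m]$. Only the $O(\log^2N)$ pairs with $\alpha\le4\beta$ and $\beta\le2\bar m$ can contribute.

\paragraph{Hashing.}
Fix such a pair, and a parameter $C\ge64$. Independently and uniformly, assign each vertex to one of $P=\lceil C\bar m/\beta\rceil$ \emph{groups}, and each potential arc to one of $H=\lceil C\beta/\alpha\rceil$ \emph{slots}. The \emph{cell} $c(e)$ of $e=(u,v)$ is the pair consisting of the group of $u$ and the slot of~$e$. The number of cells is $PH=O(C^2m/\alpha)$.

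Name the arcs by distinct strings in $\{0,1\}^\nu$, where $\nu=O(\log N)$. For a cell $c$ with group~$\Gamma$, and for $\sigma\in\{0,1\}^\nu$, let
\[
    y_{c,\sigma}=\Bigl(\frac1\alpha\sum_{e:\,c(e)=c}(-1)^{\sigma\cdot e}x_e,\ \ \frac1\beta\sum_{u\in\Gamma}\outd(u),\ \ \frac1\beta\sum_{u\in\Gamma}\ind(u)\Bigr).
\]
This is a linear function of~$x$. For $e\in\{0,1\}^\nu$, define
\[
    A_c(e)=\sqrt\alpha\,\E_\sigma\,(-1)^{\sigma\cdot e}F(y_{c,\sigma}).
\]
Our approximation to $p^{\alpha,\beta}$ is the vector $\tilde p^{\alpha,\beta}$ with entries $A_{c(e)}(e)$.

\begin{lemma}\label{lem:hash}
$\E\|\tilde p^{\alpha,\beta}-p^{\alpha,\beta}\|^2=O(C^{-2/3}m)$.
\end{lemma}

\begin{proof}
Let $\eta=C^{-1/3}\le\frac14$. We classify the arcs with $x_e>0$. Call $e=(u,v)$ \emph{low} if $\deg(u)\le2\beta$. A low arc is \emph{clean} if the other vertices in the group of $u$ have total degree at most $\eta\beta$, and the other arcs in its cell have total multiplicity at most $\eta\alpha$. A low arc that is not clean is \emph{dirty}.

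For a low arc, the expectations of these two totals are at most $2m/P\le2\beta/C$ and $(2\beta+m/P)/H\le3\alpha/C$. By Markov's inequality, the arc is dirty with probability at most $5/(C\eta)=5\eta^2$.

Let $p_c$ be the restriction of $p^{\alpha,\beta}$ to the arcs in cell~$c$. The squared error is at most $\sum_c\|A_c-p_c\|^2$, and we bound each term.

Suppose first that $c$ contains a clean arc $e=(u,v)$. Then $p_c$ is supported on~$e$, and $y_{c,\sigma}$ is within $O(\eta)$ of
\[
    \bigl((-1)^{\sigma\cdot e}x_e/\alpha,\ \outd(u)/\beta,\ \ind(u)/\beta\bigr).
\]
The function $F$ is Lipschitz and is odd in its first argument here, so Parseval's identity gives $\|A_c-p_c\|^2=O(\eta^2\alpha)$. If $x_e<\alpha/4$, both vectors vanish. In either case the error is $O(\eta^2x_e)$.

Suppose next that $c$ has no clean arc, and let $m_c$ be the total multiplicity of its dirty arcs. We have $F(t,t_1,t_2)^2=O(|t|)$, and $p_c$ vanishes on arcs that are not low. So $\|p_c\|^2=O(m_c)$. If some arc of positive multiplicity in $c$ is not low, then the group has total degree above $2\beta$, and $A_c=0$. Otherwise all such arcs are dirty, and $\|A_c\|^2=\alpha\E_\sigma F(y_{c,\sigma})^2=O(m_c)$. In either case the error is $O(m_c)$.

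Summing over the cells and taking expectations gives $O(\eta^2m)$.
\end{proof}

Let $\tilde p$ and $\tilde q$ be the sums of these approximations over all scales. Take $C$ to be a sufficiently large constant multiple of $\log^6N$. By Lemma~\ref{lem:hash} and Markov's inequality, with probability at least $0.9$ both $\|\tilde p-p\|$ and $\|\tilde q-q\|$ are at most $\delta\sqrt m/6$. In that event $|\la\tilde p,\tilde q\ra-V|\le\delta m/2$.

\paragraph{The sketch.}
By Fourier inversion, $F(y)=\int\widehat F(\theta)\,\ee(\la\theta,y\ra)\,d\theta$, where $\widehat F$ is integrable on~$\R^3$. For each $\theta\in\R^3$, the state
\[
    \psi_\theta=\frac1{\sqrt{PH2^\nu}}\sum_{c,\sigma}\ee(\la\theta,y_{c,\sigma}\ra)\ket{c,\sigma}
\]
is a phase sketch of $x$ on $O(\log N)$ qubits. Let $T$ apply the Hadamard transform to $\sigma$, and then send $\ket{c,e}$ to $\ket e$ if $e$ is an arc with $c(e)=c$, and to zero otherwise. Then $T$ is a contraction that does not depend on~$x$, and
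\[
    \tilde p^{\alpha,\beta}=\sqrt{\alpha PH}\int\widehat F(\theta)\,T\psi_\theta\,d\theta,\qquad\text{with }\sqrt{\alpha PH}=O(C\sqrt m).
\]
There is a similar formula for $\tilde q^{\alpha',\beta'}$, involving $F'$, $T'$ and $\psi'_{\theta'}$.

Draw $\theta$ and $\theta'$ independently, with densities proportional to $|\widehat F|$ and $|\widehat{F'}|$. Then $\la\tilde p^{\alpha,\beta},\tilde q^{\alpha',\beta'}\ra$ equals a known factor of size $O(C^2m)$ times
\[
    \E_{\theta,\theta'}\operatorname{Re}\bigl(\varphi\,\la T\psi_\theta,T'\psi'_{\theta'}\ra\bigr),
\]
where $\varphi=\varphi(\theta,\theta')$ is a known complex number of modulus one. The real part here is the expectation, in the phase sketch $(\psi_\theta\oplus\psi'_{\theta'})/\sqrt2$, of the observable
\[
    \begin{pmatrix}0&\varphi\,T^\dagger T'\\ \overline\varphi\,T'^\dagger T&0\end{pmatrix},
\]
whose operator norm is at most one. By Hoeffding's inequality, $\polylog(N)$ independent repetitions for each of the $O(\log^4N)$ choices of scales estimate $\la\tilde p,\tilde q\ra$ to within $\delta m/2$, with probability at least~$0.9$.

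To remove the assumption on $\bar m$, keep a copy of the whole sketch for each of the $O(\log N)$ possible powers of two. Keep also an exact counter for~$m$, which is a linear sketch, and use it at the end to select the right copy. The result is a public-coin phase sketch on $\polylog(N)$ qubits that succeeds with probability at least~$0.8$. The sampling argument of Corollary~\ref{cor:main} removes the coins at a cost of $O(\log N)$ further qubits, leaving success probability at least $2/3$. \qed

\end{document}
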